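\documentclass[letterpaper,12pt]{article}
\usepackage[left=2cm,top=3cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Finite Length of Particle Paths Under Mean Curvature Flow}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that along the mean curvature flow of any closed embedded surface in $\R^3$, the maximum of the curvature is integrable in time, both up to the first singular time and through singularities. Hence every point of the surface travels a uniformly bounded distance, and the parametrizations converge uniformly at the first singular time. Nothing is assumed about the singularities, and the exponent of integrability is optimal. The estimate also holds in all dimensions for flows with neck or conical singularities, and for two-convex flows with an a priori constant. The main tools are the control of the axis of a neck by the \L ojasiewicz inequality, as used by Gianniotis-Haslhofer and Du to bound the diameter, and the multiplicity one theorem of Bamler-Kleiner. This extends the finite length theorem of Lee-Zhu to arbitrary embedded surfaces and makes it uniform.
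\end{abstract}

\tableofcontents

\section{Introduction}
Let $F:M\times[0,T)\to\R^{n+1}$, with $\partial_tF=\vec H$, be a mean curvature flow of closed embedded hypersurfaces $M_t=F(M,t)$, and let $T$ be its first singular time. The maximum principle bounds the curvature from below:
\begin{equation}\label{lower}
\max_{M_t}|A|\geq\frac{1}{\sqrt{2(T-t)}}.
\end{equation}
If the reverse inequality holds up to a constant (the Type I case), then the speed is integrable in time and the maps $F(\cdot,t)$ converge uniformly, see \cite{Hui90,Sto94}. At a Type II singularity, however, a tip can run along a thin tube at a much higher speed. This leads to the following problem about the \emph{particle paths} $t\mapsto F(p,t)$.

\begin{problem}[finite length problem]\label{prob}
Does every particle path have finite length? Do the maps $F(\cdot,t)$ converge as $t\nearrow T$?
\end{problem}

\noindent For a mean convex flow, the particle paths are the gradient lines of the arrival time. The first question then asks whether \L ojasiewicz's theorem on analytic functions holds for this function, which in general is not even $C^2$. This is part of a conjecture of Colding-Minicozzi \cite{CM19}, which also predicts that the paths have limit tangents (the Arnold-Thom property). The following is known.

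\begin{theorem}[{Colding-Minicozzi \cite{CM19}, Lee-Zhu \cite{LZ24}}]
A particle path that converges to a singular point has finite length and a limit tangent if the flow is mean convex with $C^2$ arrival time, or if its singularities are spheres, necks or nondegenerate cylinders.
\end{theorem}

\noindent In $\R^3$ this covers mean convex surfaces, two-spheres and generic surfaces. It does not cover arbitrary surfaces, and it concerns one path at a time.

A related question is whether curves \emph{within a time slice} can become long. The intrinsic diameter and $\int_{M_t}|A|^{n-1}$ were bounded by Gianniotis-Haslhofer \cite{GH20} for two-convex flows, by Du \cite{Du21} for flows with neck or conical singularities, and by Huang-Jiang \cite{HJ25} for all embedded surfaces in $\R^3$. There are also space-time volume estimates for the regions of high curvature \cite{CHN13,FL25,HJ25}. These treat each curvature scale separately, and at best they place $\max|A|$ in weak $L^1$ as a function of time. That allows the rate $(T-t)^{-1}$ and does not bound a length. Nor can they be summed over the scales, since a thin torus shrinking to a circle saturates them at every scale.

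\subsection{Main results}
We solve Problem \ref{prob} for surfaces by proving a strong $L^1$ bound. For a weak flow we put $|A|=\infty$ at singular points, and a supremum over the empty set is zero. The innermost and outermost flows of a closed embedded surface are weak flows that agree with the smooth flow before the first singular time, see \cite{BK23}.

\begin{theorem}[integral bound for surfaces]\label{main}
Let $\{M_t\}_{t\geq0}$ be the innermost or the outermost flow of a smooth closed embedded surface in $\R^3$. Then
$$
\int_0^\infty\sup_{M_t}|A|\,dt<\infty.
$$
In particular, $\int_0^T\max_{M_t}|A|\,dt<\infty$ for the smooth flow.
\end{theorem}

\noindent For higher dimensions we recall some terminology. A singularity is of \emph{neck type} if a tangent flow is the round shrinking $S^{n-1}\times\R$ with multiplicity one. It is of \emph{conical type} if a tangent flow is a smooth asymptotically conical shrinker with multiplicity one. A mean convex hypersurface is \emph{$\alpha$-noncollapsed} if it has interior and exterior tangent balls of radius $\alpha/H$ at every point.

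\begin{theorem}[integral bound in all dimensions]\label{main2}
Let $M_0\subset\R^{n+1}$ be a smooth closed embedded hypersurface, $n\geq2$.
\begin{enumerate}[(i)]
\item Suppose that $M_0\subset B(0,D)$ is $\alpha$-noncollapsed, that $|A|\leq\gamma$, and that its two smallest principal curvatures satisfy $\lambda_1+\lambda_2\geq\beta H>0$. Then its level set flow satisfies
$$\int_0^\infty\sup_{M_t}|A|\,dt\leq C(n,\alpha,\beta,\gamma,D).$$
\item If all singularities at the first singular time $T$ are of neck or conical type, then $\int_0^T\max_{M_t}|A|\,dt<\infty$.
\end{enumerate}
\end{theorem}

\noindent The exponent cannot be raised. For every $m\geq3$, Angenent-Vel\'azquez \cite{AV97} found closed embedded flows with $\max|A|\sim(T-t)^{-1+1/m}$, so there is no $p>1$ such that $\max|A|\in L^p$ for all flows. Some hypothesis is also needed in high dimensions, because flows forming a Simons cone can blow up faster than any given power \cite{Vel94}.

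\begin{corollary}[finite length and uniform convergence]\label{paths}
Let $F$ be the smooth flow of any closed embedded surface in $\R^3$, or a smooth flow as in Theorem \ref{main2}. Then
$$\sup_{p\in M}\int_0^T|\partial_tF(p,t)|\,dt<\infty,$$
and $F(\cdot,t)$ converges uniformly to a continuous map $F_T$. Every point reached by the flow at time $T$, and in particular every singular point, is the endpoint of a particle path.
\end{corollary}

\begin{corollary}[blow-up rate, singular times and arrival time]\label{cor}
\leavevmode
\begin{enumerate}[(i)]
\item In the setting of Corollary \ref{paths}, for every $a>0$ the set of times with $\max_{M_t}|A|\geq a/(T-t)$ has finite measure with respect to $dt/(T-t)$.
\item In the setting of Theorem \ref{main}, the bounded maximal intervals $I$ of regular times satisfy $\sum_I|I|^{1/2}<\infty$.
\item In the setting of Theorem \ref{main2}(i), the arrival time $u$ satisfies
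$$\int_0^{\max u}\Big(\inf_{\{u=t\}}|\nabla u|\Big)^{-1}dt\leq C(n,\alpha,\beta,\gamma,D).$$
\end{enumerate}
\end{corollary}

\noindent Part (iii) is the integrated form of the Kurdyka-\L ojasiewicz inequality \cite{Kur98}. To the best of our knowledge, the $L^1$ bound is new even for mean convex surfaces. Theorem \ref{main} and part (ii) are analogous to the estimates of Foias-Guillop\'e-Temam \cite{FGT81} and Leray \cite{Ler34} for the Navier-Stokes equations.

We do not prove that limit tangents exist at the singularities not covered by \cite{CM19,LZ24}. We also leave Problem \ref{prob} open for degenerate singularities modeled on $S^{n-k}\times\R^k$ with $k\geq2$.

\subsection{Ideas and key ingredients}
The central idea comes from \cite{GH20,Du21}. By the \L ojasiewicz inequality of Colding-Minicozzi \cite{CM15}, a neck that persists over many scales has essentially the same axis at all of them. Those papers deduce that a tube in one time slice is a Lipschitz graph over a line. We use the same fact in space-time, to label every small region near a neck by its position on one fixed axis.

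The flow near a neck then splits into two parts:
\begin{itemize}
\item \emph{terminal regions}, where the Gaussian density has dropped, for instance around a tip;
\item the \emph{neck region}, which is smooth at the scale of its distance from the terminal regions.
\end{itemize}
The terminal regions lie over intervals of the axis with disjoint interiors, so their sizes $\delta_i$ have a bounded sum. By induction on the density, each contributes at most $C\delta_i$ to the integral.

The neck region cannot be treated by adding up balls, since that sum diverges. The new step is to use the \emph{order} of the terminal regions along the axis. If $t_i$ is the time of the $i$-th one, then $|A|\leq C\max_i|t-t_i|^{-1/2}$ in the neck region, and neighbors satisfy $|t_{i+1}-t_i|^{1/2}\leq C\delta_i$. A telescoping inequality now bounds the integral by $C\sum_i\delta_i$.

Near any other shrinker the points of high density cluster around a single point, and a geometric series suffices. Thus we need neither the no cylinder conjecture nor uniqueness of general tangent flows. The induction on the density follows the pattern of \cite{CHN13,NV17}, which was also used in \cite{FL25,HJ25}. The function $\delta$ in Section \ref{sec:neck} is a regularized stopping scale in the manner of David-Semmes \cite{DS91}.

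\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:pre} fixes notation and states the results that we quote.
\item Section \ref{sec:lim} isolates the one hypothesis that we use and states a local estimate (Theorem \ref{local}).
\item Section \ref{sec:pinch} describes the scales at which the density is almost constant.
\item Section \ref{sec:dec} sets up the induction and decomposes the flow.
\item Section \ref{sec:neck} estimates the curvature near a neck.
\item Section \ref{sec:end} completes the proofs.
\end{itemize}

\section{Preliminaries}\label{sec:pre}
Fix $n\geq2$ and $\Lambda<\infty$. A \emph{flow} is a unit-regular integral Brakke flow $\M=\{\mu_t\}_{t\in[0,T)}$ in $\R^{n+1}$, with $T\leq\infty$ and entropy at most $\Lambda$, see \cite{Ilm94,Whi05}. We write $M_t$ for the time $t$ slice of its space-time support. For $X=(x,t_X)$ and $Y=(y,t_Y)$ let
$$d(X,Y)=\max\{|x-y|,|t_X-t_Y|^{1/2}\}.$$
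The flow obtained by moving $X$ to the origin and dilating parabolically by $\lambda$ is denoted by $D_\lambda(\M-X)$.

\begin{definition}[density ratio]
For $0<r\leq\sqrt{t_X}$ we set
$$
\Theta(X,r)=\int\Phi_X(\cdot,t_X-r^2)\,d\mu_{t_X-r^2},\qquad \Phi_X(z,t)=\frac{e^{-|z-x|^2/4(t_X-t)}}{(4\pi(t_X-t))^{n/2}}.
$$
\end{definition}

\noindent By Huisken's monotonicity formula \cite{Hui90}, $\Theta(X,r)$ is nondecreasing in $r$. If it is constant, then the flow shrinks self-similarly to $X$. For $X$ in the support it lies in $[1,\Lambda]$. Every sequence of flows has a subsequence that converges as Radon measures at each time \cite{Ilm94}, and by the entropy bound the Gaussian integrals converge too.

We record two consequences. First, comparing $\Phi_X$ and $\Phi_Y$ at the time $t_X-r^2$ gives $C_0=C_0(n,\Lambda)$ with
\begin{equation}\label{cont}
\Theta(Y,r/2)\leq\Theta(X,r)+C_0\,\frac{d(X,Y)}{r}\qquad\text{if } d(X,Y)\leq r/2.
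\end{equation}
Second, if $\M_i\to\M_\infty$ on $\{t<0\}$, $Y_i\to Y$ and $s_i\to0$, then
\begin{equation}\label{usc}
\limsup_{i\to\infty}\Theta_{\M_i}(Y_i,s_i)\leq\int\Phi_Y(\cdot,\tau)\,d\mu^\infty_\tau\qquad\text{for all }\tau<\min\{0,t_Y\}.
\end{equation}

\begin{theorem}[{local regularity, \cite{Whi05}, \cite[Sec.~4]{SW20}}]\label{reg}
There are $\eps_0\in(0,\frac14)$ and $C_1<\infty$, depending only on $n$ and $\Lambda$, with the following property. If $X$ lies in the support of a flow and $\Theta(X,r)\leq1+3\eps_0$, then $X$ is a regular point and $|A|(X)\leq C_1/r$. Moreover, if a sequence of flows converges to a smooth flow of multiplicity one, then the convergence is locally smooth.
\end{theorem}

\begin{definition}[$\eps$-neck]
Let $e$ be a unit vector. The pair $(X,r)$ is an \emph{$\eps$-neck with axis $e$} if, in $B(0,\eps^{-1})\times[-\eps^{-1},-\eps]$, the flow $D_{1/r}(\M-X)$ is smooth with multiplicity one and $\eps$-close in $C^{\lfloor1/\eps\rfloor}$ to the round cylinder $S^{n-1}\times\R$ that shrinks to the line $\R e$ at time $0$.
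\end{definition}

\begin{theorem}[{rigidity of necks, \cite{CIM15}}]\label{rigid}
There is $\eps_*=\eps_*(n,\Lambda)>0$ such that a smooth self-shrinking flow with entropy at most $\Lambda$, for which $(0,1)$ is a $2\eps_*$-neck, is a round shrinking $S^{n-1}\times\R$.
\end{theorem}

\noindent The next result is the key input. It follows from the \L ojasiewicz inequality \cite[Thm 6.1]{CM15}, which applies to Brakke flows as well (see also \cite{CM16}).

\begin{theorem}[{small axis tilt, \cite[Prop 4.1]{GH20}, \cite[Prop 7.2]{Du21}}]\label{tilt}
There is $\eps_1=\eps_1(n,\Lambda)>0$ with the following property. If $(X,s)$ is an $\eps_1$-neck with axis $e(s)$ for every $s\in[s_0,s_1]$, then, up to the signs of the axes, $|e(s)-e(s_1)|\leq\frac14$ for all $s\in[s_0,s_1]$.
\end{theorem}

\noindent The point is that $\eps_1$ does not depend on the ratio $s_1/s_0$.

\section{Limit shrinkers}\label{sec:lim}
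Let $\F$ be a family of flows and fix $t_0>0$. For $\M\in\F$, let $\mathcal S(\M)$ be the part of its support where $t_0\leq t<T$. For $X\in\mathcal S(\M)$ put
$$P(X,r)=\{Y\in\mathcal S(\M):d(X,Y)\leq r\}.$$

\begin{definition}[admissible family]
A \emph{limit shrinker} of $\F$ is a limit on $\{t<0\}$ of flows $D_{\lambda_i}(\M_i-X_i)$, with $\M_i\in\F$, $X_i\in\mathcal S(\M_i)$ and $\lambda_i\to\infty$, that shrinks self-similarly to the origin. We call $\F$ \emph{admissible} if
\begin{enumerate}[(a)]
\item every limit shrinker is $\{\sqrt{-t}\,\Sigma\}_{t<0}$ with multiplicity one, for a smooth embedded $\Sigma$, and
\item whenever such a $\Sigma$ is invariant under the translations along a line, it is a hyperplane or a round $S^{n-1}\times\R$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{adm}
For every $t_0>0$, the following families are admissible:
\begin{enumerate}[(i)]
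\item a single flow as in Theorem \ref{main};
\item all flows as in Theorem \ref{main2}(i), with $n,\alpha,\beta,\gamma,D$ fixed;
\item a single flow as in Theorem \ref{main2}(ii).
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Bamler-Kleiner \cite[Thms 1.1 and 1.2]{BK23} proved that the innermost and outermost flows are almost regular, and that so is every blow-up limit of them, including those with moving centers. In particular, these are unit-regular Brakke flows that are smooth, embedded and of multiplicity one at almost every time. A limit shrinker therefore has these properties at every negative time. If $\Sigma$ is invariant along a line, it is the product of that line with an embedded shrinking curve. Such a curve is a straight line or a round circle \cite{AL86}.

(ii) The initial hypersurfaces lie in $B(0,D)$ and have two-sided tangent balls of radius $\alpha/(\sqrt n\gamma)$, so their entropies are uniformly bounded. Their level set flows are unit-regular Brakke flows of multiplicity one, which remain $\alpha$-noncollapsed and satisfy $\lambda_1+\lambda_2\geq\beta H$, see \cite{Whi00,Whi15,HK17}. By the convergence and structure theorems of \cite{HK17}, a self-shrinking blow-up limit of $\alpha$-noncollapsed flows is a hyperplane, a round sphere or a round cylinder, with multiplicity one. The inequality $\lambda_1+\lambda_2\geq\beta H$ excludes all cylinders except $S^{n-1}\times\R$.

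(iii) We may assume that $X_i\to X_\infty$. If $X_\infty$ is not singular, the limit is a hyperplane.

Suppose that $X_\infty$ is of neck type. By \cite[Thm 1.12]{BL26}, which extends \cite{CHH22,CHHW22}, every blow-up limit at $X_\infty$ is either a multiplicity one hyperplane, or a convex ancient flow asymptotic as $t\to-\infty$ to a round sphere or a round $S^{n-1}\times\R$. A self-shrinking flow equals its asymptotic flow, so (a) and (b) hold.

Suppose that $X_\infty$ is of conical type. Its tangent flow $\{\sqrt{-t}\,\Sigma\}$ is unique by \cite{CS21}. Since $\Sigma$ is smoothly asymptotic to a regular cone, this flow has density at most one at every $Y\neq0$ with $t_Y\leq0$. In particular $\Sigma$ is not invariant along a line. Put $d_i=d(X_i,X_\infty)$. If $\lambda_id_i\to0$, then the limit shrinker is the tangent flow. Otherwise $\lambda_id_i\geq c>0$ along a subsequence. After rescaling about $X_\infty$ by $1/d_i$, the points $X_i$ subconverge to some $Y\neq0$ with $t_Y\leq0$. Hence
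$$\lim_{s\to0}\limsup_{i\to\infty}\Theta(X_i,s/\lambda_i)\leq\lim_{s\to0}\limsup_{i\to\infty}\Theta(X_i,sd_i/c)\leq1.$$
So the limit shrinker has density ratio one and is a hyperplane.
\end{proof}

\noindent All our results follow from the next scale-invariant estimate.

\begin{theorem}[local estimate]\label{local}
If $\F$ is admissible, then there are $C<\infty$ and $r_0>0$ such that for all $\M\in\F$, $X\in\mathcal S(\M)$ and $r\leq r_0$,
$$
\int\sup\{|A|(Y):Y\in P(X,r),\ t_Y=t\}\,dt\leq Cr.
$$
\end{theorem}

\noindent From now on $\F$ is a fixed admissible family. All points are taken in $\mathcal S(\M)$ for some $\M\in\F$, and all constants are independent of $\M$.

\section{Pinched scales and stability of necks}\label{sec:pinch}
In this section we fix a number $E>1$.

\begin{definition}[pinched scale]
Let $0<\eta\leq\min\{\frac14,\sqrt{t_0}\}$. The pair $(X,s)$ is \emph{$\eta$-pinched} if $s\leq\eta^2$ and
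$$
E-\eta\leq\Theta(X,\eta s)\leq\Theta(X,s/\eta)\leq E+\eta.
$$
\end{definition}

\noindent Suppose that $(X_i,s_i)$ is $\eta_i$-pinched and $\eta_i\to0$. Then a subsequence of $D_{1/s_i}(\M_i-X_i)$ converges to a flow whose density ratios at the origin all equal $E$. This is a limit shrinker $\{\sqrt{-t}\,\Sigma\}$. By admissibility $\Sigma$ is smooth with multiplicity one, so the convergence is locally smooth on $\{t<0\}$. Since $E>1$, $\Sigma$ is not a hyperplane.

\begin{lemma}[two pinched points give a neck]\label{two}
For every $\eps>0$ there is $\eta>0$ with the following property. If $t_Y\leq t_X$, $s=d(X,Y)>0$, and both $(X,s)$ and $(Y,s)$ are $\eta$-pinched, then $(X,s)$ is an $\eps$-neck.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\eta_i\to0$ and pass to a limit as above. The rescaled points $Y_i$ subconverge to a point $Y$ with $d(0,Y)=1$ and $t_Y\leq0$. For each $\tau<t_Y$, the integrals $\int\Phi_{Y_i}(\cdot,\tau)\,d\mu^i_\tau$ tend to $E$. Hence all density ratios of the limit at $Y$ equal $E>1$.

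The limit is smooth with multiplicity one at negative times, so $t_Y=0$ and $|y|=1$. It shrinks self-similarly both to $0$ and to $Y$. Thus $\vec H(z)=-z^\perp/2=-(z-y)^\perp/2$ on $\Sigma$, and $y$ is everywhere tangent to $\Sigma$. By admissibility $\Sigma$ is a round $S^{n-1}\times\R$. Smooth convergence now gives a contradiction.
\end{proof}

\noindent The next lemma plays the role of the backwards stability of necks in \cite{GH20,Du21}.

\begin{lemma}[stability of necks]\label{stab}
For every $\eps\in(0,\eps_*]$ there is $\eta>0$ with the following property. Suppose that $(X,s)$ is $\eta$-pinched for all $s$ in an interval $I$ and is an $\eps_*$-neck for one $s\in I$. Then $(X,s)$ is an $\eps$-neck for all $s\in I$.
\end{lemma}

\begin{proof}
By iteration it suffices to show that if $(X,s)$ is an $\eta$-pinched $\eps_*$-neck, then $(X,s')$ is an $\eps$-neck for all $s'\in[s/2,2s]$. Counterexamples with $\eta_i\to0$ would subconverge smoothly to a shrinker for which $(0,1)$ is a $2\eps_*$-neck. By Theorem \ref{rigid} it is a round cylinder, which is a contradiction.
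\end{proof}

\begin{lemma}[regularity away from the axis]\label{off}
There are $\eps_2>0$ and $c\in(0,\frac12)$ with the following property. If $(X,s)$ is an $\eps_2$-neck with axis $e$, $d(X,Y)=s$ and $|\langle y-x,e\rangle|\leq\frac34s$, then $\Theta(Y,cs)\leq1+\eps_0$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\eps_2$ and $c$ tending to zero, normalized so that $X=0$, $s=1$ and $e$ is fixed. The flows converge on $\{t<0\}$ to the shrinking cylinder $\{\mu^\infty_t\}$. The points $Y_i$ subconverge to a point $Y$ with $d(0,Y)=1$ and $|\langle y,e\rangle|\leq\frac34$. So $Y$ is not on the singular line $\R e\times\{0\}$.

Consider the limit of $\int\Phi_Y(\cdot,\tau)\,d\mu^\infty_\tau$ as $\tau\nearrow\min\{0,t_Y\}$. If $t_Y<0$, it is at most one, because the cylinder is smooth at that time. If $t_Y=0$, it is zero, because $y\notin\R e$. If $t_Y>0$, it is zero, because the kernel stays below a fixed Gaussian while the radius of the cylinder tends to zero. In each case \eqref{usc} gives a contradiction.
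\end{proof}

\section{Decomposition of the flow}\label{sec:dec}
For $K>0$ and $V\subset\mathcal S(\M)$, define the upper integral
$$
\|V\|_K=\int^*\sup\big\{\min\{|A|(Y),K\}:Y\in V,\ t_Y=t\big\}\,dt.
$$
It is monotone and countably subadditive in $V$. The truncation lets us ignore very small scales, and no constant below depends on $K$.

\begin{definition}[good level]
A number $E$ is \emph{good} if there are positive constants $\sigma,R_0,C$ such that for all $\M\in\F$, $X\in\mathcal S(\M)$, $R\leq R_0$ and $K>0$,
$$
\Theta(X,R)\leq E\quad\Longrightarrow\quad\|P(X,\sigma R)\|_K\leq CR.
$$
\end{definition}

\noindent Any number below a good one is good. The level $1+2\eps_0$ is good: by \eqref{cont} and Theorem \ref{reg}, the hypothesis gives $|A|\leq2C_1/R$ on $P(X,\sigma R)$ for small $\sigma$, and this set spans a time interval of length at most $2\sigma^2R^2$.

\begin{proposition}[inductive step]\label{step}
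If $E\geq1+2\eps_0$ and all numbers less than $E$ are good, then some number greater than $E$ is good.
\end{proposition}

\noindent The proof occupies this section and the next. We choose constants in the following order.
\begin{enumerate}[(1)]
\item Let $\eps=\frac12\min\{\eps_*,\eps_1,\eps_2\}$.
\item Choose $\eta<\min\{\eps_0,\sqrt{t_0}\}$ so that Lemmas \ref{two} and \ref{stab} hold for $E$ and $\eps$. The level $E-\eta$ is good; denote its constants by $\sigma',R_0',C'$.
\item Choose $\sigma\leq\eta^2/8$ with $C_0\sigma\leq\eta/2$, so small that the following holds. If $(X,s)$ is an $\eps$-neck with axis $e$ and $d(X,Z)\leq4\sigma s/\eta$, then $(Z,s)$ is a $2\eps$-neck with axis $e$.
\item Let $R_0=\min\{\eta,R_0'\}$.
\end{enumerate}
We will show that $E+\eta/2$ is good with these $\sigma$ and $R_0$. Suppose that $R\leq R_0$ and $\Theta(\bar X,R)\leq E+\eta/2$, and put
$$r=\sigma R,\qquad U=P(\bar X,r),\qquad \bar s=\eta R/2.$$
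Our goal is the bound $\|U\|_K\leq Cr$. If $K\leq1/r$, then $\|U\|_K\leq2Kr^2\leq2r$, so we assume $K>1/r$.

\begin{definition}[stopping scale]
For $X\in U$ let
$$
\rho(X)=\max\Big\{K^{-1},\ \sup\{s\in(0,r]:\Theta(X,s)<E-\eta\}\Big\}\in[K^{-1},r].
$$
\end{definition}

\noindent By \eqref{cont} we have $\Theta(X,R/2)\leq E+\eta$ on $U$. Together with monotonicity this gives:
\begin{equation}\label{pinch}
\text{if }\rho(X)<r,\text{ then }(X,s)\text{ is $\eta$-pinched for all } s\in(\rho(X)/\eta,\bar s].
\end{equation}
By (3), $2r\leq r/\eta<\bar s$, so this interval is not empty.

\begin{lemma}[sets of low density]\label{low}
Suppose that $V\subset U$ has diameter at most $Ns$ and that $\rho\geq s$ on $V$. Then $\|V\|_K\leq C(N)s$.
\end{lemma}

\begin{proof}
If $s\leq K^{-1}$, then $\|V\|_K\leq K(Ns)^2\leq N^2s$. Otherwise $\Theta(Y,s/2)<E-\eta$ for every $Y\in V$. Since $E-\eta$ is good, $\|P(Y,\sigma's/2)\|_K\leq C's/2$. A number of these balls depending only on $n$, $N$ and $\sigma'$ covers $V$.
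\end{proof}

\begin{theorem}[point or neck alternative]\label{dec}
At least one of the following holds.
\begin{enumerate}[(a)]
\item For all $X,Y\in U$ we have $d(X,Y)\leq\eta^{-1}\max\{\rho(X),\rho(Y)\}$.
\item There is a unit vector $e$ with the following property. If $X,Y\in U$ and $s=d(X,Y)$ satisfy $\rho(X)<\eta s$ and $|\langle y-x,e\rangle|\leq s/2$, then
$$|A|(Y)\leq\frac{C_1}{cs}\qquad\text{and}\qquad\rho(Y)\geq cs.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (a) fails for two points $X',Y'$, labeled so that $t_{Y'}\leq t_{X'}$. Their distance $s'$ is at most $2r$, and both stopping scales are less than $\eta s'<r$. By \eqref{pinch} and Lemma \ref{two}, $(X',s')$ is an $\eps$-neck. By Lemma \ref{stab}, so is $(X',\bar s)$. Let $e$ be its axis.

Now let $X,Y,s$ be as in (b). Then $\rho(X)<2\eta r<r$ and $s\in(\rho(X)/\eta,\bar s]$. Since $d(X',X)\leq2r=4\sigma\bar s/\eta$, the choice (3) shows that $(X,\bar s)$ is a $2\eps$-neck with axis $e$. By \eqref{pinch} and Lemma \ref{stab}, $X$ is the center of an $\eps$-neck at every scale in $[s,\bar s]$. By Theorem \ref{tilt}, the axis $e'$ of $(X,s)$ can be chosen with $|e'-e|\leq\frac14$. Therefore
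$$|\langle y-x,e'\rangle|\leq\tfrac12s+\tfrac14|y-x|\leq\tfrac34s,$$
and Lemma \ref{off} gives $\Theta(Y,cs)\leq1+\eps_0$. The curvature bound follows from Theorem \ref{reg}. The bound on $\rho(Y)$ follows because $1+\eps_0<E-\eta$ and $cs\leq r$.
\end{proof}

\noindent In case (a) we can finish at once. For $j\geq1$, the set $V_j=\{X\in U:2^{-j}r\leq\rho(X)\leq2^{1-j}r\}$ has diameter at most $2\eta^{-1}2^{-j}r$. These sets cover $U$, so Lemma \ref{low} gives
\begin{equation}\label{casea}
\|U\|_K\leq\sum_{j\geq1}\|V_j\|_K\leq C\sum_{j\geq1}2^{-j}r=Cr.
\end{equation}

\section{Estimate in the neck region}\label{sec:neck}
We begin with an elementary inequality. The times in it need not be monotone in $i$.

\begin{lemma}[telescoping inequality]\label{tel}
If $t_1,\dots,t_m$ lie in an interval $J$, then
$$
\int_J\max_{1\leq i\leq m}|t-t_i|^{-1/2}\,dt\leq2\sqrt2\Big(|J|^{1/2}+\sum_{i=1}^{m-1}|t_{i+1}-t_i|^{1/2}\Big).
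$$
\end{lemma}

\begin{proof}
Let $f_i(t)=|t-t_i|^{-1/2}$. Then $\max_if_i\leq f_1+\sum_i(f_{i+1}-f_i)_+$ almost everywhere, and $\int_Jf_1\leq2\sqrt2\,|J|^{1/2}$. By translation, reflection and scaling,
$$
\int_\R(f_{i+1}-f_i)_+\,dt=|t_{i+1}-t_i|^{1/2}\int_{1/2}^\infty\big(|t-1|^{-1/2}-t^{-1/2}\big)\,dt=2\sqrt2\,|t_{i+1}-t_i|^{1/2}.\qedhere
$$
\end{proof}

\begin{proposition}[neck estimate]\label{neck}
In case (b) of Theorem \ref{dec}, we have $\|U\|_K\leq Cr$.
\end{proposition}

\begin{proof}
Let $\pi(X)=\langle x-\bar x,e\rangle$, so that $\pi(U)\subset[-r,r]$, and let $L=\max\{\eta^{-1},c^{-1}\}\geq2$. We first note that
\begin{equation}\label{cone}
d(X,Y)\leq L\big(\rho(X)+\rho(Y)+|\pi(X)-\pi(Y)|\big)\qquad\text{for all }X,Y\in U.
\end{equation}
Indeed, if this failed, then $s=d(X,Y)$ would satisfy the hypotheses of (b) and also $\rho(Y)<cs$, contrary to the conclusion of (b).

\medskip\noindent\textbf{Step 1: a partition of the axis.} For $a\in\R$ define
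$$
\delta(a)=\inf_{X\in U}\big(\rho(X)+|\pi(X)-a|\big).
$$
This function is $1$-Lipschitz and at least $K^{-1}$. Taking $X=\bar X$ shows that $\delta\leq2r$ on $[-r,r]$. Put
$$a_1=-r,\qquad\delta_i=\delta(a_i),\qquad a_{i+1}=a_i+\tfrac12\delta_i,$$
and let $m$ be the first index with $a_{m+1}>r$. Then $a_{m+1}\leq2r$, so
\begin{equation}\label{sum}
\sum_{i=1}^m\delta_i=2(a_{m+1}-a_1)\leq6r.
\end{equation}
On $I_i=[a_i,a_{i+1}]$ we have $\frac12\delta_i\leq\delta\leq\frac32\delta_i$. Choose $X_i=(x_i,t_i)\in U$ with
\begin{equation}\label{center}
\rho(X_i)+|\pi(X_i)-a_i|\leq2\delta_i.
\end{equation}
For $i<m$, \eqref{cone} and \eqref{center} give
\begin{equation}\label{chain}
|t_{i+1}-t_i|^{1/2}\leq d(X_i,X_{i+1})\leq L\big(2\delta_i+2\delta_{i+1}+\tfrac12\delta_i\big)\leq6L\delta_i.
\end{equation}

\medskip\noindent\textbf{Step 2: the terminal regions.} Let
$$
V_i=\{Y\in U:\pi(Y)\in I_i,\ d(Y,X_i)\leq5L\delta_i\}.
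$$
For $Y\in V_i$, the definition of $\delta$ gives $\rho(Y)\geq\delta(\pi(Y))\geq\frac12\delta_i$. Also $V_i$ has diameter at most $10L\delta_i$. By Lemma \ref{low} and \eqref{sum},
\begin{equation}\label{term}
\sum_{i=1}^m\|V_i\|_K\leq C\sum_{i=1}^m\delta_i\leq Cr.
\end{equation}

\medskip\noindent\textbf{Step 3: the neck region.} Let $W=U\setminus\bigcup_iV_i$ and $Y\in W$. Choose $i$ with $\pi(Y)\in I_i$. Then $s=d(Y,X_i)>5L\delta_i$. By \eqref{center},
$$\rho(X_i)\leq2\delta_i<\eta s,\qquad|\pi(Y)-\pi(X_i)|\leq\tfrac52\delta_i\leq\tfrac12s.$$
So (b) applies to $X_i$ and $Y$, and
$$
|A|(Y)\leq\frac{C_1}{cs}\leq\frac{C_1}{c}\,|t_Y-t_i|^{-1/2}.
$$
All times occurring in $U$ lie in an interval $J$ of length $2r^2$. Using Lemma \ref{tel}, then \eqref{chain}, then \eqref{sum}, we obtain
$$
\|W\|_K\leq C\int_J\max_i|t-t_i|^{-1/2}\,dt\leq C\Big(r+\sum_i\delta_i\Big)\leq Cr.
$$
Together with \eqref{term}, this proves the proposition.
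\end{proof}

\noindent By \eqref{casea} and Proposition \ref{neck}, the level $E+\eta/2$ is good. This proves Proposition \ref{step}.

\section{Completion of the proof}\label{sec:end}
\begin{proof}[Proof of Theorem \ref{local}]
The supremum of the good levels is at least $1+2\eps_0$, and every smaller number is good. By Proposition \ref{step} this supremum cannot be finite. Hence $\Lambda$ is good. All density ratios are at most $\Lambda$, so $\|P(X,r)\|_K\leq Cr$ for all $X$, all $K$ and all $r\leq r_0$.

The regular set is open, so $|A|$ is upper semicontinuous on the support. The suprema in question are therefore measurable functions of $t$. Letting $K\to\infty$, we conclude by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Choose $t_0>0$ so that the flow is smooth on $[0,t_0]$ and its curvature there is at most twice the initial maximum. In Theorem \ref{main2}(i), $t_0$ can be chosen to depend only on $n,\alpha,\gamma$, with $2\gamma$ as the curvature bound. This controls the integral over $[0,t_0]$.

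By Proposition \ref{adm}, Theorem \ref{local} applies. If $M_0\subset B(0,D)$, comparison with a shrinking sphere shows that the support lies in $B(0,D)\times[0,D^2/2n]$. So $\mathcal S(\M)$ is covered by sets $P(X,r_0)$ whose number depends only on $n,D,r_0$. Adding the estimates of Theorem \ref{local} over this cover gives the result. In Theorem \ref{main2}(i) all constants depend only on the family, that is, on $n,\alpha,\beta,\gamma,D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{paths}]
Since $|\partial_tF|=|H|\leq\sqrt n\,|A|$, for all $p\in M$ and $s<t<T$ we have
$$
|F(p,t)-F(p,s)|\leq\int_s^t|\partial_\tau F(p,\tau)|\,d\tau\leq\sqrt n\int_s^T\max_{M_\tau}|A|\,d\tau.
$$
The right side is finite, does not depend on $p$, and tends to zero as $s\nearrow T$. This gives the length bound and the uniform convergence to a continuous map $F_T$.

If $x$ is reached at time $T$, then $x=\lim F(p_i,t_i)$ for some $p_i\in M$ and $t_i\nearrow T$. Passing to a subsequence with $p_i\to p$, uniform convergence gives $x=F_T(p)$.
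\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) On the set in question, $(T-t)^{-1}\leq a^{-1}\max_{M_t}|A|$, and the right side is integrable.

(ii) On such an interval $I$ the flow is smooth and closed, and the right endpoint of $I$ is a singular time. So \eqref{lower} holds with $T$ replaced by this endpoint, and $\int_I\max|A|\,dt\geq\sqrt{2|I|}$. Summing over $I$ and applying Theorem \ref{main} gives the claim.

(iii) At regular points $|\nabla u|^{-1}=H\leq\sqrt n\,|A|$, and at singular points $|A|=\infty$. Hence $(\inf_{\{u=t\}}|\nabla u|)^{-1}\leq\sqrt n\,\sup_{M_t}|A|$ for every $t$, and Theorem \ref{main2}(i) applies.
\end{proof}

\end{document}
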